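# THE PALM MEASURE AND BULK UNIVERSALITY FOR β-ENSEMBLES WITH ARBITRARY WEIGHTS

Claude

*Autonomous unpublished manuscript*

Let $0<\beta\le 2$. We prove that the $\beta$-ensemble of an arbitrary compactly supported measure on the line converges locally to the $\mathrm{Sine}_\beta$ process at every point where the measure has a finite positive derivative. We also obtain bulk universality for varying weights under a second-order condition on the potential at a single point. The main tool is the domination of the Palm measure by the ensemble, which takes over the role played for $\beta=2$ by the reproducing kernel.

**1. Introduction and statement of the main results.** The $\beta$-ensemble with $n$ points attached to a measure $\mu$ on $\mathbb R$ is the random set $X_n(\mu)=\{x_1,\dots,x_n\}$ with law

$$\frac{1}{n!\,Z_n(\mu)}\prod_{i<i'}|x_i-x_{i'}|^\beta\,d\mu(x_1)\cdots d\mu(x_n),\tag{1}$$

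where the normalizing constant $Z_n(\mu)$ is assumed to be finite and positive. For $\beta=1$ and $\beta=2$ these are the eigenvalue laws of orthogonally and unitarily invariant random matrices. The bulk universality problem asks for which $\mu$ the points near a fixed $x_0$, suitably magnified, converge to the $\mathrm{Sine}_\beta$ process of Valkó and Virág [25]. We denote this process by $\mathsf S_\lambda$ when it is scaled to have intensity $\lambda$, and we let $\mathsf S_0$ be the empty process.

For $\beta=2$ the problem is solved. Lubinsky [19] showed that continuity and positivity of the density at $x_0$ suffice, provided $\mu$ is regular in the sense of Stahl and Totik; see [24] for extensions. Eichinger, Lukić and Simanek [9] removed the regularity assumption. Eichinger, Lukić and Woracek [10] then identified the exact local condition for convergence of the Christoffel–Darboux kernel, namely

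$$\lim_{\varepsilon\downarrow0}\frac{\mu([x_0,x_0+\varepsilon])}{\varepsilon}=\lim_{\varepsilon\downarrow0}\frac{\mu([x_0-\varepsilon,x_0])}{\varepsilon}\in(0,\infty).\tag{2}$$

All these proofs use the determinantal structure.

For $\beta\ne2$ much less is known. The theorems of Deift and Gioev [7] for $\beta=1,4$, and those of Bourgade, Erdős and Yau [5, 6], Shcherbina [22] and Bekerman, Figalli and Guionnet [2] for general $\beta$, concern weights $e^{-nV}$ with $V$ analytic or at least $C^4$. They also make global assumptions on the equilibrium measure. Rougher potentials are accessible through [11, 17], but only after averaging $x_0$ over a macroscopic interval. To our knowledge, no analogue of Lubinsky's theorem was available for any $\beta\neq2$, including $\beta=1$.

Our first main result is that condition (2) suffices for every $\beta\le2$. For $n\ge2$, put

$$r_n=\inf\{r>0;\ E\,X_n(\mu)([x_0-r,x_0+r])\ge1\}.$$

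THEOREM 1. *Let $0<\beta\le2$ and let $\mu$ be a finite compactly supported measure satisfying (2). Then $r_n\to0$, and $(X_n(\mu)-x_0)/(2r_n)$ converges in law to $\mathsf S_1$. All correlation measures converge vaguely. The same holds for a measure with finite moments and unbounded support, provided $r_n\to0$.*

By Lebesgue's differentiation theorem, universality therefore holds almost everywhere with respect to the absolutely continuous part of $\mu$. The support may be a Cantor set of positive length, and the singular part may be dense.

Theorem 1 comes from a statement about sequences of measures $\mu_j$ and arbitrary integers $n_j\ge1$. We introduce the following conditions.

CONDITION A. The measures $\mu_j$ converge vaguely to the Lebesgue measure.

CONDITION B. For some $K\ge0$, $\ \sup_j\int(1+|x|)^{-K}d\mu_j(x)<\infty$.

CONDITION C. For some $\varepsilon>0$, $\ \sup_jE\,X_{n_j}(\mu_j)([-\varepsilon,\varepsilon])<\infty$.

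THEOREM 2. *Let $0<\beta\le2$ and assume Conditions A, B and C. Then every subsequence of $X_{n_j}(\mu_j)$ has a further subsequence which converges to $\mathsf S_\lambda$, in law and with all correlation measures, for some constant $\lambda\ge0$.*

When the macroscopic distribution of the points is known, the scale can be identified and an external field can be added.

THEOREM 3. *Let $0<\beta\le2$. Suppose that $d\mu_n=w\,e^{-\beta nV}dx$ in a fixed neighborhood of $x_0$, where $w$ is continuous and positive at $x_0$ and*

$$V(x)=V(x_0)+V'(x_0)(x-x_0)+O((x-x_0)^2).$$

*Suppose that $n^{-1}X_n(\mu_n)$ converges weakly, in probability, to a probability measure $\sigma$. Assume that near $x_0$ the measure $\sigma$ has a density, which is continuous at $x_0$ with value $\lambda>0$, and that*

$$V(x)-V(x_0)=\int\log\Big|\frac{x-s}{x_0-s}\Big|\,d\sigma(s)\qquad\text{for $x$ near $x_0$.}\tag{3}$$

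*Then $n(X_n(\mu_n)-x_0)$ converges in law to $\mathsf S_\lambda$.*

Convergence to the equilibrium measure is the classical law of large numbers (see, e.g., [14]), and (3) is its Euler–Lagrange equation. The case $V=0$ extends Lubinsky's theorem to $\beta\le 2$.

The starting point of the proofs is an idea of Goldman [12]. He showed that a determinantal process dominates its reduced Palm measure, by transferring the question to a finite set, where the results of Lyons and of Borcea, Brändén and Liggett apply (see [4, 20]). For the Ginibre process he deduced that the two differ by exactly one point. This domination makes sense without a kernel. Write $d\mu_x(y)=|x-y|^\beta d\mu(y)$. The reduced Palm process of $X_n(\mu)$ at $x$ is $X_{n-1}(\mu_x)$, and the mean measure of $X_n(\mu)$ is $\rho_n^\mu\,d\mu$, where

$$\rho_n^\mu(x)=Z_{n-1}(\mu_x)/Z_n(\mu).$$

Our intermediate result is the following.

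THEOREM 4. *Let $0<\beta\le2$, let $n\ge2$, and let $\mu$ be a finite measure with compact infinite support. Then, for all real $x$ and $y$,*

$$|x-y|^\beta\rho_{n-1}^{\mu_x}(y)\le\rho_n^\mu(y).\tag{4}$$

Thus the mean measure of the Palm process is obtained by removing a probability measure from that of the ensemble. For $\beta=2$, the function $\rho_n^\mu$ is the diagonal of the Christoffel–Darboux kernel. We shall see that (4) gives $\rho_n^\mu$ the two monotonicity properties on which Lubinsky's method is based. Inequality (4) is false for $\beta>2$, and we obtain no universality result in that range.

Section 2 collects notation and quoted results. Theorem 4 is proved in Section 3; the statement needed afterwards is Proposition 7. In Section 4 we show that Conditions A, B and C force the characteristic polynomials to converge to entire functions with regularly distributed zeros. Section 5 compares the resulting conditional ensembles with those of the sine process and proves Theorems 1–3. An electrostatic lemma is proved in the Appendix.

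**2. Preliminaries.** We identify configurations with counting measures and use the vague topology. Convergence in law is equivalent to convergence of Laplace functionals. Throughout, $\varphi\ge0$ is an arbitrary continuous function with compact support, and

$$\Lambda_n(\mu)=-\log Ee^{-X_n(\mu)(\varphi)}=\log\frac{Z_n(\mu)}{Z_n(e^{-\varphi}\mu)},\qquad \mathcal L(\lambda)=Ee^{-\mathsf S_\lambda(\varphi)}.$$

By convention $Z_0=1$ and $\Lambda_0=0$. The function $\mathcal L$ is continuous on $[0,\infty)$.

Multiplying $\mu$ by a constant $c>0$ does not change $X_n(\mu)$, and $\rho_n^{c\mu}=\rho_n^\mu/c$. Formula (1) also shows that, given the points outside an interval $J$, the $m$ points inside have the law of

$$X_m(|g|^\beta\mu|_J),\qquad g(z)=\prod_{\xi\in X_n(\mu)\setminus J}(z-\xi).\tag{5}$$

We use only one known convergence theorem. If $e^{i\theta_1},\dots,e^{i\theta_n}$, with $|\theta_a|<\pi$, is the circular $\beta$-ensemble, then $\{n\theta_a/2\pi\}$ converges in law to the stationary process $\mathsf S_1$ (Killip and Stoiciu [15]; the limit is identified with that of [25] in [21]). The substitution $x=R\tan(\theta/2)$, with $R=n/(\pi\lambda)$, turns this into

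$$X_n\big((1+x^2/R^2)^{-1-\beta(n-1)/2}dx\big)\longrightarrow\mathsf S_\lambda,\qquad\lambda>0.\tag{6}$$

These ensembles satisfy Conditions A, B and C.

A polynomial is *stable* if it does not vanish when all its variables lie in the open upper half-plane.

LEMMA 1 ([3, 26]). *If the matrices $A_i$ are positive semidefinite, then $\det(\sum z_iA_i)$ is stable or identically zero. The class of polynomials which are stable or zero is preserved by differentiation, by giving a variable a real value, by multiplying variables by positive constants, and by limits of bounded degree.*

The next statement is the strong Szegő theorem, in its monotone form.

LEMMA 2 ([23], Chapter 6). *Let $(e^{i\theta_a})_{a\le M}$ be the circular ensemble with $\beta=2$, and let $f$ be a real trigonometric polynomial with mean zero. Then $E\exp\sum_af(\theta_a)$ increases with $M$ to $\exp\sum_{k\ge1}k|\hat f_k|^2$.*

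**3. Domination of the Palm measure, proof of Theorem 4.** As in [12], we first work on a finite set. Fix distinct real points $x_1,\dots,x_q$ and $n\le q$. The letter $A$ denotes an $n$-element subset of $\{1,\dots,q\}$, and $\Delta(A)=\prod_{i<i'\in A}|x_i-x_{i'}|$.

Let $\mathcal S$ be the class of positive functions $c(A)$ such that $\sum_Ac(A)\prod_{i\in A}z_i$ is stable. Write $c\simeq c'$ if $\log(c/c')$ is an affine function of the vector $1_A$. By Lemma 1, $\mathcal S$ is invariant under $\simeq$ and closed under positive limits.

PROPOSITION 3. *For $0<\beta\le2$, the function $\Delta^\beta$ belongs to $\mathcal S$.*

We know of no published proof for $\beta<2$, so we give one. We add to a determinantal gas many particles confined to small circles of the complex plane. The circles act as conductors, and a fine mixture of conductors weakens the logarithmic repulsion by a constant factor.

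Let $\mathcal E(\sigma,\tau)=-\iint\log|z-z'|\,d\sigma(z)\,d\tau(z')$. A *system of conductors* $\Gamma$ is a finite family of circles $\gamma_1,\dots,\gamma_N$ bounding disjoint closed discs that avoid the points $x_i$. Let $\Sigma(\Gamma)$ be the space of signed measures with a smooth density on these circles and total mass zero on each of them. For $u\in\mathbb R^q$, put $\delta_u=\sum u_i\delta_{x_i}$ and

$$Q_\Gamma(u)=-\inf_{\sigma\in\Sigma(\Gamma)}\big[\mathcal E(\sigma,\sigma)+2\mathcal E(\delta_u,\sigma)\big].$$

LEMMA 4. *$Q_\Gamma$ is a quadratic form, and $\Delta(A)^2\exp Q_\Gamma(1_A)$ belongs to $\mathcal S$.*

PROOF. Let $o_\ell$ be the center of $\gamma_\ell$ and $\omega_\ell$ the uniform probability measure on $\gamma_\ell$. Fix $M\ge1$ and set

$$d\nu_\ell(y)=\prod_{\ell'\ne\ell}|y-o_{\ell'}|^{-2M}d\omega_\ell(y),\qquad v(y)=(1,y,\dots,y^{n+NM-1})^T.$$

Apply Lemma 1 to

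$$\det\Big(\sum_iz_i\,v(x_i)v(x_i)^*+\sum_\ell t_\ell\int vv^*\,d\nu_\ell\Big)$$

and extract the coefficient of $\prod t_\ell^M$. By the Cauchy–Binet formula, $\mathcal S$ contains the function $c_M(A)$ defined as follows. Take the squared modulus of the Vandermonde determinant of the points $(x_i)_{i\in A}$ and $(y_{\ell,a})_{\ell\le N,a\le M}$, and integrate it against $\prod d\nu_\ell(y_{\ell,a})$.

Put $\sigma_\ell=\sum_a\delta_{y_{\ell,a}}-M\omega_\ell$ and $\sigma=\sum\sigma_\ell$. Outside its disc, $\omega_\ell$ has the same potential as $\delta_{o_\ell}$. The densities of the $\nu_\ell$ therefore cancel the mean interaction between different circles, and

$$c_M(A)\simeq\Delta(A)^2\,E\exp\Big\{-\sum_{\ell\ne\ell'}\mathcal E(\sigma_\ell,\sigma_{\ell'})-2\mathcal E(\delta_{1_A},\sigma)\Big\},\tag{7}$$

where the circles now carry independent circular ensembles with $\beta=2$.

Let $\zeta$ be the sequence of real and imaginary parts of the numbers $\sqrt{2/k}\int e^{ik\theta}d\sigma_\ell$, for $k\ge1$ and $\ell\le N$. The exponent in (7) equals $-\frac12\langle\zeta,B\zeta\rangle-\langle a,\zeta\rangle$, where $a$ is linear in $1_A$. The kernels involved are real-analytic, so the entries of $a$ and of the symmetric matrix $B$ decay exponentially in the frequencies. In particular $B$ is trace class.

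For $\sigma\in\Sigma(\Gamma)$, the same coordinates give $\sum_\ell\mathcal E(\sigma_\ell,\sigma_\ell)=\frac12|\zeta|^2$, and hence $\mathcal E(\sigma,\sigma)=\frac12\langle\zeta,(1+B)\zeta\rangle$. This extends to $\zeta\in\ell^2$ as a multiple of the Dirichlet integral of the potential of $\sigma$, which vanishes only when $\zeta=0$. As $B$ is compact, $1+B\ge\varepsilon$ for some $\varepsilon\in(0,1)$. It follows that

$$Q_\Gamma(1_A)=\tfrac12\langle a,(1+B)^{-1}a\rangle.$$

The same computation applies to any $u\in\mathbb R^q$, so $Q_\Gamma$ is a quadratic form.

By Lemma 2, the coordinates of the random sequence $\zeta$ converge in law, as $M\to\infty$, to independent standard Gaussian variables. Moreover, for every $M$ and every finitely supported $b$,

$$Ee^{\langle b,\zeta\rangle}\le e^{|b|^2/2}.\tag{8}$$

In particular each coordinate has second moment at most $1$. The high frequencies thus contribute to the exponent an error which is small in $L^1$ uniformly in $M$, and the exponent converges in law to its Gaussian counterpart.

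To check uniform integrability, choose $p>1$ with $p(1-\varepsilon)<1$. Truncate $a$ and $B$ to finitely many frequencies. Let $B^-$ be the negative part of the truncated matrix and $G$ a standard Gaussian vector. By (8),

$$Ee^{-\frac p2\langle\zeta,B\zeta\rangle-p\langle a,\zeta\rangle}\le Ee^{\langle(pB^-)^{1/2}G-pa,\zeta\rangle}\le Ee^{\frac12|(pB^-)^{1/2}G-pa|^2}.$$

The last term is bounded independently of $M$ and of the truncation, because $\|pB^-\|\le p(1-\varepsilon)$ and the trace of $B^-$ is bounded. Fatou's lemma removes the truncation.

The expectation in (7) therefore converges to the Gaussian integral $\det(1+B)^{-1/2}\exp Q_\Gamma(1_A)$, which proves the lemma. □

For small $r>0$, put

$$\mathcal E_r(u)=-\sum_{i\ne i'}u_iu_{i'}\log|x_i-x_{i'}|-|u|^2\log r.$$

LEMMA 5. *Let $\kappa>1$. There is a constant $C$ such that, for every small $r>0$, some sequence $\Gamma_j$ of systems of conductors satisfies*

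$$\limsup_j\big|Q_{\Gamma_j}(u)-(1-1/\kappa)\mathcal E_r(u)\big|\le Cr^2|u|^2\qquad\text{whenever }\textstyle\sum u_i=0.$$

The proof is given in the Appendix.

PROOF OF PROPOSITION 3. For $\beta=2$, take $\Gamma$ empty in Lemma 4. Otherwise let $\kappa=2/\beta$, fix a set $A_0$, and put $u=1_A-1_{A_0}$. Both $Q_\Gamma(1_A)-Q_\Gamma(u)$ and $\mathcal E_r(u)+2\log\Delta(A)$ are affine functions of $1_A$. By Lemma 4, $\mathcal S$ contains

$$\Delta(A)^{2/\kappa}\exp\{Q_{\Gamma_j}(u)-(1-1/\kappa)\mathcal E_r(u)\}.$$

Let $r\to0$, with $j=j(r)$ large enough, and apply Lemma 5. □

PROOF OF THEOREM 4. We may assume $x\ne y$. We have

$$Z_n(\mu+s\delta_x+t\delta_y)=a+bs+ct+dst,$$

where $a=Z_n(\mu)$, $b=Z_{n-1}(\mu_x)$, $c=Z_{n-1}(\mu_y)$ and $d=|x-y|^\beta Z_{n-2}((\mu_x)_y)$. If $\mu$ has finite support, this polynomial is stable or zero by Proposition 3 and Lemma 1. Weak approximation of $\mu$ shows that it is stable in our case too.

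Its zero $t=-(a+bs)/(c+ds)$ has imaginary part $(ad-bc)\operatorname{Im}s/|c+ds|^2$. Hence $ad\le bc$, which is (4). □

In the next two statements, all measures are finite and have compact infinite support.

COROLLARY 6. (a) *If $\mu\le\nu$, then $\rho_n^\nu\le\rho_n^\mu$ on $\mathbb R$.*

(b) *If $p\ne0$ is a polynomial of degree at most $d$ with only real zeros, then $|p|^\beta\rho_n^{|p|^\beta\mu}\le\rho_{n+d}^\mu$ on $\mathbb R$.*

PROOF. Part (a) is clear for $n=1$. For $n\ge2$, let $\eta=\mu+t(\nu-\mu)$. Then

$$\frac d{dt}\log\rho_n^\eta(x)=\int\big[|x-y|^\beta\rho_{n-1}^{\eta_x}(y)-\rho_n^\eta(y)\big]\,d(\nu-\mu)(y)\le0$$

by (4). For (b), apply (4) once for each zero of $p$. If the degree is less than $d$, use also the inequality $\rho_n^\mu\le\rho_{n+1}^\mu$, which follows from (4) by letting $x\to\infty$. □

PROPOSITION 7. *Let $p$ be as in Corollary 6 and let $c\ge1$. Suppose that $|p|^\beta\nu'\le c\,\nu$ on $\mathbb R$, and that $\nu\le c\,|p|^\beta\nu'$ on the support of $\varphi$. Then*

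$$\Lambda_m(\nu)\le c^2\Lambda_{m+d}(\nu').$$

PROOF. The case $m=0$ is trivial. Otherwise, differentiating $\log Z_m(e^{-t\varphi}\nu)$ gives

$$\Lambda_m(\nu)=\int_0^1\!\!\int\varphi\,e^{-t\varphi}\rho_m^{e^{-t\varphi}\nu}\,d\nu\,dt.$$

By Corollary 6(a), $\rho_m^{e^{-t\varphi}\nu}\le c\,\rho_m^{e^{-t\varphi}|p|^\beta\nu'}$. Now bound $d\nu$ by $c|p|^\beta d\nu'$ and apply Corollary 6(b). □

COROLLARY 8. *For every ensemble $X=X_n(\mu)$ with $0<\beta\le 2$, every Borel set $J$ and every $k\geq 1$, the $k$th factorial moment of $X(J)$ is at most $(EX(J))^k$. In particular $\operatorname{Var}X(J)\le EX(J)$.*

PROOF. By approximation in total variation, we may assume that $\mu$ has compact infinite support. For $k\le n$, the $k$-point correlation function with respect to $\mu$ is

$$\prod_{i=1}^k|p_i(y_i)|^\beta\rho_{n-i+1}^{|p_i|^\beta\mu}(y_i),\qquad p_i(z)=\prod_{i'<i}(z-y_{i'}).$$

By Corollary 6(b), it is at most $\prod_i\rho_n^\mu(y_i)$. □

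REMARK 9. Take $n=2$, let $\mu$ approach a measure carried by two points $u,v$, and optimize over their masses. Then (4) yields

$$(|x-y||u-v|)^{\beta/2}\le(|x-u||y-v|)^{\beta/2}+(|x-v||y-u|)^{\beta/2}.$$

For $x<u<y<v$ there is equality at $\beta=2$. Hence (4) fails for every $\beta>2$.

**4. Limits of characteristic polynomials.** We assume Conditions A, B and C, and write $X_j=X_{n_j}(\mu_j)$. After a change of scale, Condition C holds for $I=[-1,1]$. Put

$$P_j(z)=\prod_{\xi\in X_j}(z-\xi),\qquad N_j=\Big(\int_I|P_j|^\beta d\mu_j\Big)^{1/\beta},\qquad f_j=P_j/N_j,$$

with $f_j=P_j$ if $N_j=0$. Put also

$$D_j=\operatorname{dist}(0,X_j),\qquad T_j=X_j(I)+\sum_{\xi\in X_j}\frac{N_j^\beta}{(1+|\xi|)^{K+\beta}|P_j'(\xi)|^\beta}.$$

The first lemma uses the exchange identity for random Lagrange polynomials, which Ameur [1] employed for planar Coulomb gases.

LEMMA 10. *We have $\sup_jET_j<\infty$.*

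PROOF. We omit the index $j$. For a configuration $Y$ of $n-1$ points, let $P_Y$ be the monic polynomial with zeros $Y$, and put $W(Y)=\int_I|P_Y|^\beta d\mu$. Separating one variable in (1) gives, for $F\ge0$,

$$E\sum_{\xi\in X}F(\xi,X\setminus\xi)=\frac{Z_{n-1}(\mu)}{Z_n(\mu)}\,E\int F(y,Y)|P_Y(y)|^\beta d\mu(y),\qquad Y=X_{n-1}(\mu).$$

Apply this to $F=1_I(y)$, and then to $F=(1+|y|)^{-K}W(Y)/|P_Y(y)|^\beta$, with $F=0$ where $P_Y(y)=0$. We obtain

$$E\sum_{\xi\in X}\frac{W(X\setminus\xi)}{(1+|\xi|)^K|P'(\xi)|^\beta}\le EX(I)\int(1+|y|)^{-K}d\mu(y).$$

Finally, $N^\beta\le(1+|\xi|)^\beta W(X\setminus\xi)$. □

The next two lemmas are deterministic. They are close in spirit to Krein's theorem on entire functions whose reciprocal is a sum of simple fractions [18]. Set $K'=1+K/\beta$.

LEMMA 11. *Suppose that $T_j\le M$ and $D_j\le M$ for all large $j$. Then the sequence $(f_j)$ is locally uniformly bounded on $\mathbb C$, and there is $c>0$ such that, for large $j$,*

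$$|f_j(z)|\ge c\,|\operatorname{Im}z|\,(1+|z|)^{-K'},\qquad z\in\mathbb C.\tag{9}$$

PROOF. Let $F_j$ be the monic polynomial whose zeros are the points of $X_j\cap I$. Its degree is at most $M$, so it belongs to a fixed compact family. By Condition A, for large $j$,

$$\int_{[-1/2,1/2]}|F_j|^\beta d\mu_j\ge c_1>0.\tag{10}$$

Hence $N_j>0$. We omit the index $j$. The bound on $T$ gives $|f'(\xi)|\ge M^{-1/\beta}(1+|\xi|)^{-K'}$ at every zero $\xi$.

Let $z=x+iy$, and suppose that $x=(1-t)\xi+t\xi'$, where $\xi<\xi'$ are consecutive zeros and $0\le t\le1$. Write $f(z)=(z-\xi)(z-\xi')h(z)$. All zeros of $h$ are real and lie outside $[\xi,\xi']$. Thus $|h(z)|\ge|h(x)|$, and $\log|h|$ is concave on $[\xi,\xi']$. The area of the triangle with vertices $z,\xi,\xi'$ shows that $|z-\xi||z-\xi'|\ge|y|(\xi'-\xi)$. Therefore

$$|f(z)|\ge|y|\,|f'(\xi)|^{1-t}|f'(\xi')|^t\ge M^{-1/\beta}|y|\,\big(1+(1-t)|\xi|+t|\xi'|\big)^{-K'}.$$

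If $\xi$ and $\xi'$ have the same sign, then $(1-t)|\xi|+t|\xi'|=|x|$. Otherwise one of them has modulus at most $M$, and this sum is at most $|x|+2M$.

If $x$ lies beyond an extreme zero $\xi$, then $|f(z)|\ge|y||f'(\xi)|$ and $|\xi|\le\max(|x|,M)$. This proves (9).

Now write $f=FG$. The function $\log|G|$ is harmonic near the closed unit disc. By (9), it is at least $\log|\operatorname{Im}z|-C$ on the unit circle. Subtracting the Poisson integral of this integrable minorant leaves a nonnegative harmonic function in the disc. By (10) and the normalization of $f$, we have $|G|^\beta\le1/c_1$ at some point of $[-1/2,1/2]$. Harnack's inequality then bounds $|f(3i/4)|$ independently of $j$.

By (9), for a suitable constant $C$, the function

$$H(z)=\log|f(z)|+K'\log|z+i|+C\tag{11}$$

is positive and harmonic in $\operatorname{Im}z>1/2$. A second application of Harnack's inequality bounds $f$ on compact subsets of this half-plane. Since $|f(x+iy)|$ is an increasing function of $|y|$, the lemma follows. □

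We now describe the conditional ensembles that will arise in the limit. For $|t|\le1$, let

$$\Phi(t)=\int_{-1}^1\log|1-t/s|\,ds=(1+t)\log(1+t)+(1-t)\log(1-t).$$

This function is even, convex and continuous, and $\Phi(t)\ge t^2$.

DEFINITION. Consider a sequence of triples $(L,m,\nu)$, where $L\to\infty$, $m\geq0$ is an integer and $\nu$ is a measure on $[-L,L]$. It is *$\lambda$-regular* if $m/L\to2\lambda$ and $\nu$ is proportional to

$$\exp\{\beta L\,h(x/L)+o(1+x^2/L)\}\,dx.\tag{12}$$

Here the error is uniform in $x$, and the functions $h$ are concave on $(-1,1)$, vanish at $0$, and converge to $-\lambda\Phi$ in $C^2([-b,b])$ for every $b<1$.

For an entire function $f\not\equiv 0$ with real zeros, let $m_L$ be the number of its zeros in $[-L,L]$, counted with multiplicity, and put

$$g_L(z)=f(z)\Big/\prod_{|\xi|\le L}(z-\xi),\qquad d\nu_L=|g_L(x)|^\beta1_{[-L,L]}(x)\,dx.$$

LEMMA 12. *Let $f$ be a locally uniform limit of real polynomials with real zeros, and suppose that $f$ satisfies (9). Then there is $\lambda\ge0$ such that $(L,m_L,\nu_L)$ is $\lambda$-regular along every sequence $L\to\infty$.*

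PROOF. By the Herglotz representation, the function (11) is the sum of $\pi\lambda(\operatorname{Im}z-1/2)$, for some $\lambda\ge0$, and of the Poisson integral of a measure $\gamma$ with $\int(1+t^2)^{-1}d\gamma<\infty$. For $z$ in a compact subset of the upper half-plane, this integral at $Lz$ is at most $CL\int(L^2+t^2)^{-1}d\gamma=o(L)$. Hence

$$u_L(z)=L^{-1}\log|f(Lz)|\longrightarrow\pi\lambda|\operatorname{Im}z|$$

locally uniformly off the real axis.

The functions $u_L$ are subharmonic, and they are locally uniformly bounded above by monotonicity in $|\operatorname{Im}z|$. They therefore converge in $L^1_{\rm loc}(\mathbb C)$ ([13], Theorem 4.1.9). Taking Laplacians, we find that $L^{-1}\sum\delta_{\xi/L}$ converges vaguely to $\lambda\,dx$. In particular $m_L/L\to2\lambda$, and

$$v_L(z)=u_L(z)-\frac1L\sum_{|\xi|\le L}\log|z-\xi/L|\longrightarrow\pi\lambda|\operatorname{Im}z|-\lambda\int_{-1}^1\log|z-s|\,ds$$

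in $L^1_{\rm loc}$. The functions $v_L$ are harmonic in the unit disc, so there they converge locally uniformly with all derivatives. Thus

$$h(t)=v_L(t)-v_L(0)=L^{-1}\log|g_L(Lt)/g_L(0)|$$

converges to $-\lambda\Phi$ as required. Finally, $h$ is concave, because $g_L$ is a limit of polynomials whose zeros are real and lie outside $[-L,L]$. □

PROPOSITION 13. *Let $0<\beta\le2$. Along a subsequence, $X_j$ converges in law, with all correlation measures, to a process $X$ with the following properties.*

1. *One can realize $X$ together with a random $\lambda\ge0$ and random measures $\nu_L$ so that, with $m_L=X([-L,L])$, the triples $(L,m_L,\nu_L)$ are almost surely $\lambda$-regular along every sequence $L\to\infty$.*
2. *If $[-L,L]$ contains the support of $\varphi$, and $\pm L\notin X$ almost surely, then*
$$Ee^{-X(\varphi)}=Ee^{-\Lambda_{m_L}(\nu_L)}.\tag{14}$$
3. *If $\pm L\notin X$ almost surely, then $\operatorname{Var}m_L\le Em_L<\infty$.*

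PROOF. Consider $T_j$, $D_j$ and the Taylor coefficients of $f_j$ as one random element of $[0,\infty)\times[0,\infty]\times[-\infty,\infty]^{\mathbb N}$. This element determines $X_j$, and the sequence is tight by Lemma 10. By Skorokhod's theorem, we may assume that a subsequence converges almost surely.

On the event $\lim D_j<\infty$, Lemma 11 shows that $f_j$ converges locally uniformly to a function $f$ satisfying (9). By Hurwitz's theorem, $X_j$ converges to the zero set $X$ of $f$. On the complementary event, $X_j$ converges to the empty configuration, and we set $f=1$. Lemma 12 gives property 1, which is trivial when $f=1$.

Let $L$ be as in property 2. The number of points of $X_j$ in $[-L,L]$ is eventually $m_L$. If $m_L\ge1$, the polynomials $g$ of (5), divided by $N_j$, converge uniformly on $[-L,L]$ to $g_L$. By Condition A, the conditional Laplace functional of $X_j$ then converges to $e^{-\Lambda_{m_L}(\nu_L)}$. This is also true when $m_L=0$. Dominated convergence gives (14).

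For every bounded interval $J$, the variables $X_j(J)$ are tight. By Corollary 8 and Chebyshev's inequality, their means are bounded. By Corollary 8 again, all their moments are bounded. This gives property 3 and the convergence of the correlation measures. □

REMARK 14. Identity (14) is a form of the DLR equations, which were established for $\mathrm{Sine}_\beta$ in [8]. For $\beta=2$, Kuijlaars and Miña-Díaz [16] proved universality for the conditional ensembles of the sine process by Lubinsky's method. Proposition 16 below plays the same role for $\beta\le2$.

**5. Comparison with the sine process, proof of Theorems 1, 2 and 3.** Throughout this section, $0<\beta\le2$.

LEMMA 15. *Let $0<b<1$ and $0\le\lambda<b\lambda'$. Suppose that $(L,m,\nu)$ is $\lambda$-regular and that $(bL,m',\nu')$ is $\lambda'$-regular. Then*

$$\limsup\big(e^{-\Lambda_{m'}(\nu')}-e^{-\Lambda_m(\nu)}\big)\le0.$$

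PROOF. Normalize both measures as in (12), and put $a=h'(0)$, so that $a\to0$. By Taylor's formula,

$$h(t)=at-\lambda\Phi(t)+o(t^2)$$

uniformly on compact subintervals of $(-1,1)$.

The concave function $h(t)-at$ is maximal at $0$. For $b_1\le|t|<1$ it is therefore at most $-\lambda\Phi(b_1)+o(1)$. Since $\Phi$ is continuous on $[-1,1]$ and $b_1<1$ is arbitrary, the upper bound $h(t)\le at-\lambda\Phi(t)+o(t^2)$ holds uniformly on all of $(-1,1)$. The same statements hold for the second sequence, with $\lambda'$ and a slope $a'\to0$.

Use the lower bound for $\nu$ and the upper bound for $\nu'$. For $|x|<bL$ and $t=x/L$, we get

$$\frac1\beta\log\frac{d\nu'}{d\nu}(x)\le(a'-a)x+L\big[\lambda\Phi(t)-\lambda'b\,\Phi(t/b)\big]+o(1+Lt^2).$$

By convexity, $b\,\Phi(t/b)\ge\Phi(t)\ge t^2$, so the bracket is at most $-(\lambda'-\lambda)t^2$. The right-hand side is thus at most $(a'-a)x+o(1)$, uniformly in $x$.

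We remove the linear term by means of the surplus of particles $d=m'-m$, which is asymptotic to $2(b\lambda'-\lambda)L$. Let

$$p(x)=\big(1-(a'-a)x/d\big)^d.$$

Eventually $0\le p(x)\le e^{-(a'-a)x}$ on $[-bL,bL]$. Hence $|p|^\beta\nu'\le(1+o(1))\nu$ on $\mathbb R$. On the support of $\varphi$, the function $p$ and the densities of $\nu$ and $\nu'$ converge uniformly to $1$. Proposition 7 gives

$$\Lambda_m(\nu)\le(1+o(1))\Lambda_{m'}(\nu').$$

The lemma follows, since $0\le e^{-s}-e^{-(1+\varepsilon)s}\le\varepsilon$ for all $s,\varepsilon\ge0$. □

PROPOSITION 16. *For every $\lambda$-regular sequence, $e^{-\Lambda_m(\nu)}\to\mathcal L(\lambda)$.*

PROOF. Let $\lambda'>0$, and apply Proposition 13 to the ensembles (6) with parameter $\lambda'$. We obtain random triples $(L,m'_L,\nu'_L)$ attached to $\mathsf S_{\lambda'}$. By property 3, $m'_L/L\to2\lambda'$ in probability, so these triples are almost surely $\lambda'$-regular. By stationarity, (14) holds for all large $L$, that is,

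$$Ee^{-\Lambda_{m'_L}(\nu'_L)}=\mathcal L(\lambda').$$

Suppose that $\lambda'>\lambda$, and choose $b<1$ with $b\lambda'>\lambda$. Apply Lemma 15 to the given sequence and to $(bL,m'_{bL},\nu'_{bL})$, and take expectations. By Fatou's lemma,

$$\liminf e^{-\Lambda_m(\nu)}\ge\mathcal L(\lambda').$$

If $0<\lambda'<\lambda$, choose $b<1$ with $b\lambda>\lambda'$, exchange the roles of the two sequences, and use the random triples at $L/b$. This gives $\limsup e^{-\Lambda_m(\nu)}\le\mathcal L(\lambda')$.

Now let $\lambda'\to\lambda$. When $\lambda=0$, the first bound suffices because $\mathcal L(0)=1$. □

5.1. *Proof of Theorem 2.* Apply Proposition 13 to the given subsequence. All but countably many $L$ satisfy $\pm L\notin X$ almost surely. Let $L\to\infty$ through such values in (14). Proposition 16 and dominated convergence give

$$Ee^{-X(\varphi)}=E\,\mathcal L(\lambda)$$

for every $\varphi$. Thus $X$ is a mixture of the processes $\mathsf S_\lambda$. Property 3 now yields

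$$4L^2\operatorname{Var}\lambda\le\operatorname{Var}m_L\le Em_L=2L\,E\lambda<\infty.$$

Letting $L\to\infty$ shows that $\lambda$ is constant. □

5.2. *Proof of Theorem 1.* We may take $x_0=0$. By (2), $\mu$ has no atom at $0$, so $r_n>0$.

We first show that $r_n\to0$ when $\mu$ has compact support, contained in $(-R,R)$ say. Fix $0<\varepsilon<R$ and $m\ge1$, and let $p_d=(1-x^2/R^2)^d$. By Corollary 6(b), for $n\ge m+2d$,

$$EX_n(\mu)([-\varepsilon,\varepsilon])\ge EX_m(|p_d|^\beta\mu)([-\varepsilon,\varepsilon]).$$

The configurations with a point outside $[-\varepsilon,\varepsilon]$ contribute $O((1-\varepsilon^2/R^2)^{\beta d})$ to $Z_m(|p_d|^\beta\mu)$. On the other hand, every neighborhood of $0$ contains infinitely many points of the support of $\mu$. So for each small $\eta>0$, this partition function is at least $c_\eta(1-\eta^2/R^2)^{\beta dm}$. Choosing $\eta$ small enough, we see that the right-hand side above tends to $m$ as $d\to\infty$. Hence $r_n\to0$.

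Let $c$ be the limit in (2), and define $\mu_n(J)=\mu(2r_nJ)/(2cr_n)$. Then $X_n(\mu_n)$ has the law of $X_n(\mu)/(2r_n)$.

Condition A follows from (2). Since $\mu$ is finite, (2) also gives $\mu([-r,r])\le Cr$ for all $r>0$, whence Condition B with $K=2$. By the definition of $r_n$,

$$EX_n(\mu_n)\big((-\tfrac12,\tfrac12)\big)\le1\le EX_n(\mu_n)\big([-\tfrac12,\tfrac12]\big).$$

The first inequality gives Condition C. Together, the two inequalities force $\lambda=1$ for every subsequential limit in Theorem 2. □

5.3. *Proof of Theorem 3.* We may take $x_0=0$ and $V(0)=0$. For a probability measure $\tau$ and small $\delta>0$, consider the concave function

$$h_\delta[\tau](t)=\frac1\delta\int_{|s|>\delta}\log|1-\delta t/s|\,d\tau(s)-V'(0)t,\qquad|t|<1.$$

Write $X_n=X_n(\mu_n)$, condition on the points outside $[-\delta,\delta]$, and magnify by $n$. By (5), the remaining points form an ensemble $X_m(\nu)$ on $[-L,L]$, with $L=n\delta$ and

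$$d\nu\propto\frac{w(x/n)}{w(0)}\exp\big\{\beta L\,h_\delta[X_n/n](x/L)+O(\delta x^2/L)\big\}\,dx.\tag{15}$$

As $\delta\to0$, continuity of the density $\sigma'$ at $0$ gives

$$h_\delta[\sigma]''(t)=-\delta\int_{|s|>\delta}\frac{d\sigma(s)}{(s-\delta t)^2}\longrightarrow-\frac{2\lambda}{1-t^2}=-\lambda\Phi''(t),$$

locally uniformly on $(-1,1)$. Moreover, by (3),

$$h_\delta[\sigma](t)=O(\delta)-\int_{-1}^1\log|1-t/s|\,\sigma'(\delta s)\,ds\longrightarrow-\lambda\Phi(t).$$

Hence $h_\delta[\sigma]\to-\lambda\Phi$ in $C^2$ on compact subintervals. Also $\sigma([-\delta,\delta])/\delta\to2\lambda$.

Now fix $\delta$ and let $n\to\infty$. Then $m/L\to\sigma([-\delta,\delta])/\delta$ in probability, and $h_\delta[X_n/n]\to h_\delta[\sigma]$ in probability, in $C^2$ on compact subintervals. We can therefore choose $\delta_n\to0$, with $n\delta_n\to\infty$, so slowly that $m/L\to2\lambda$ and $h_{\delta_n}[X_n/n]\to-\lambda\Phi$ in probability.

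By (15), every subsequence has a further subsequence along which $(L,m,\nu)$ is almost surely $\lambda$-regular. Proposition 16 and dominated convergence show that the Laplace functional of $nX_n$ converges to $\mathcal L(\lambda)$. □

PROBLEM 1. Does Theorem 1 hold for $\beta>2$? Lemmas 10–12 are valid for every $\beta>0$. What is missing is a substitute for Proposition 7 and Corollary 8.

PROBLEM 2. For $\beta=2$, measures with a power-law behavior at $x_0$ give other universality classes, including the hard edge [10]. Find the corresponding results for $\beta<2$.

## APPENDIX: PROOF OF LEMMA 5

We use the coated-disc construction of Hashin and Shtrikman [27]. Choose $\theta\in(0,1)$ with $\kappa=(1+\theta)/(1-\theta)$.

**A.1. Step I.** Let $B_i$ be the closed disc with center $x_i$ and radius $r$, where $r$ is small enough for these discs to be disjoint. Let $\Omega$ be the complement of their union. Given $u$ with $\sum u_i=0$, let $\tau$ be the measure which spreads the mass $u_i$ uniformly on $\partial B_i$. For a signed measure $\eta$, write $U^\eta=-\int\log|\cdot-z|\,d\eta(z)$, and put $U=U^\tau$.

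By Newton's theorem,

$$\mathcal E_r(u)=\mathcal E(\tau,\tau)=\frac{e+e_0}{2\pi},\qquad e=\int_\Omega|\nabla U|^2,\quad e_0=\int_{\cup B_i}|\nabla U|^2.$$

The circle $\partial B_i$ creates no field inside $B_i$, so $e_0\le Cr^2|u|^2$. If the conductors lie in $\Omega$, then $\mathcal E(\delta_u,\sigma)=\mathcal E(\tau,\sigma)$, and

$$Q_\Gamma(u)=\mathcal E_r(u)-\frac{\mathcal D_\Gamma}{2\pi},\qquad\mathcal D_\Gamma=\inf_{\sigma\in\Sigma(\Gamma)}\int|\nabla U^{\tau+\sigma}|^2.\tag{16}$$

By Vitali's covering theorem, there is a finite family of disjoint closed discs in $\Omega$, of radii at most $1/j$, which covers $\Omega\cap\{|z|<j\}$ up to an area $1/j$. Let $\Gamma_j$ consist of the concentric circles with radii multiplied by $\sqrt\theta$.

**A.2. Step II.** Consider one disc $D$ of the family, with radius $s$, and take its center as the origin. In $D$ we have $U=U(0)+\sum_{k\ge1}\operatorname{Re}(\alpha_kz^k)$. Let $e_k(D)$ be the Dirichlet integral over $D$ of the $k$th term. Define

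$$V_k(z)=\operatorname{Re}(\alpha_kz^k)\big(1-\theta^ks^{2k}|z|^{-2k}\big)\qquad\text{for }\sqrt\theta s\le|z|\le s,$$

and $V_k=0$ for $|z|\le\sqrt\theta s$.

The function $V_k$ is continuous, and it is harmonic in the annulus. On $\partial D$, its value and its normal derivative are those of $\operatorname{Re}(\alpha_kz^k)$ multiplied by $1-\theta^k$ and $1+\theta^k$, respectively. Its Dirichlet integral is therefore $(1-\theta^{2k})e_k(D)$.

In each disc $D$, put

$$\widetilde U=U(0)+\sum_k\frac{V_k}{1-\theta^k},\qquad \mathbf J=\sum_k\frac{\nabla V_k}{1+\theta^k}.$$

Outside the discs, put $\widetilde U=U$ and $\mathbf J=\nabla U$. With $\kappa_k=(1+\theta^k)/(1-\theta^k)\in[1,\kappa]$, we have

$$\int_D|\nabla\widetilde U|^2=\sum_k\kappa_ke_k(D),\qquad\int_D|\mathbf J|^2=\sum_ke_k(D)/\kappa_k.$$

On $\Omega$, the second derivatives of $U$ are $O((1+|z|)^{-3})$, with a constant depending on $r$ and $u$. Hence

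$$\sum_D\sum_{k\ge2}e_k(D)=\sum_D\int_D|\nabla U-\nabla U(\text{center of }D)|^2=O(j^{-2}).$$

Moreover $\sum_D\int_D|\nabla U|^2\to e$. Since $\kappa_1=\kappa$, it follows that

$$\int|\nabla\widetilde U|^2\to\kappa e+e_0,\qquad\int|\mathbf J|^2\to e/\kappa+e_0.\tag{17}$$

**A.3. Step III.** The normal component of $\mathbf J$ is continuous across each $\partial D$. Thus $\operatorname{div}\mathbf J=-2\pi(\tau+\sigma)$ for some $\sigma\in\Sigma(\Gamma_j)$. The field $\mathbf J-\nabla U^{\tau+\sigma}$ is square integrable and divergence free, hence orthogonal to $\nabla U^{\tau+\sigma}$. This gives

$$\mathcal D_{\Gamma_j}\le\int|\mathbf J|^2.$$

On the other hand, $\widetilde U$ is continuous, is constant on each conductor, and agrees with $U$ outside the discs. For every $\sigma\in\Sigma(\Gamma_j)$, therefore,

$$\int\nabla U^{\tau+\sigma}\cdot\nabla\widetilde U=2\pi\int\widetilde U\,d(\tau+\sigma)=2\pi\int U\,d\tau=e+e_0.$$

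By the Cauchy–Schwarz inequality, $\mathcal D_{\Gamma_j}\ge(e+e_0)^2/\int|\nabla\widetilde U|^2$. Combining both bounds with (17), we obtain

$$\frac{e+e_0}\kappa\le\liminf_j\mathcal D_{\Gamma_j}\le\limsup_j\mathcal D_{\Gamma_j}\le\frac{e+e_0}\kappa+e_0.$$

Together with (16) and the bound on $e_0$, this proves the lemma. □
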